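# Canonical bases and finite-dimensional representations of quantized quiver varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Bezrukavnikov and Losev that counts the finite-dimensional irreducible representations of quantized Nakajima quiver varieties. The proof covers all quivers without loops and all parameters. We label these representations by a canonical basis and compute their dimensions. We also prove Etingof's conjecture on the aspherical parameters of wreath-product symplectic reflection algebras.

## 1. Introduction

Two basic questions about a quantized quiver variety are which finite-dimensional representations it has, and when it has finite homological dimension. Tsvelikhovskiy [T] studies both for the bouquets, the simplest wild quivers. The general answers are the subject of conjectures in [E] and [BL]. We settle the first question for all quivers without loops, and the second for wreath products.

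Let $Q$ be a quiver without loops, with vertex set $I$, simple roots $\epsilon_i$ and Kac–Moody algebra $\mathfrak g$. Put
$$\langle\alpha,\beta\rangle=\sum_i\alpha_i\beta_i-\sum_{i\to j}\alpha_i\beta_j,\qquad(\alpha,\beta)=\langle\alpha,\beta\rangle+\langle\beta,\alpha\rangle .$$
Fix $\lambda\in\mathbb C^I$. A real root $\beta$ is *integral* if $\lambda\cdot\beta\in\mathbb Z$.

### The counting conjecture

Fix a dimension vector $v$, a framing $w$ and a generic stability $\theta$. Let $\mathcal A^\theta_\lambda(v)$ be the quantization of the quiver variety, $\mathcal A_\lambda(v)$ its algebra of global sections, and $\rho^{-1}(0)$ the central fibre. Put $\omega=\sum w_i\omega_i$ and $\nu=\omega-v$. Nakajima identified the top homology of $\rho^{-1}(0)$ with the weight space $L_\omega[\nu]$ of the integrable $\mathfrak g$-module $L_\omega$.

Let $\mathfrak a\subset\mathfrak g$ be generated by the Cartan subalgebra and the integral real root spaces. Let $L_\omega^{\mathfrak a}$ be the $\mathfrak a$-submodule generated by the extremal weight spaces.

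**Theorem A.** *The characteristic cycle map*
$$\mathsf{CC}:K_0\big(\mathcal A^\theta_\lambda(v)\text{-mod}_{\rho^{-1}(0)}\big)_{\mathbb C}\to L_\omega[\nu]$$
*is injective with image $L^{\mathfrak a}_\omega[\nu]$. In particular, whenever derived localization holds, $\mathcal A_\lambda(v)$ has exactly $\dim L^{\mathfrak a}_\omega[\nu]$ finite-dimensional irreducible representations.*

The description of the image is the main conjecture of [BL] (Conjecture 1.1). Bezrukavnikov and Losev proved the lower bound
$$L^{\mathfrak a}_\omega[\nu]\subset\operatorname{Im}\mathsf{CC}\tag{1}$$
for all $Q$, and we use it. They proved equality in finite type and for wreath products. Losev [Lo2] proved it in affine type, and for integral $\lambda$ it follows from Webster [W]. Wild quivers with non-integral $\lambda$ remained open. Injectivity is attributed in [BL] to unpublished work of Baranovsky and Ginzburg, which we do not use.

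### Classification and dimensions

Let $R_v$ be the space of $v$-dimensional representations of $Q$, with no framing, and let $G_v=\prod GL(v_i)$. A $D(R_v)$-module is *$\lambda$-equivariant* if it has a compatible rational $G_v$-action with derivative $\xi_R-\sum\lambda_i\operatorname{tr}\xi_i$. It is *admissible* if it is also finitely generated and has finite $G_v$-multiplicities.

Let $\Pi_\lambda$ be the set of positive integral real roots that are not sums of two or more such roots. We will see that $((\beta,\gamma))_{\beta,\gamma\in\Pi_\lambda}$ is a generalized Cartan matrix. Let $\mathbf f_\lambda$ be the positive half of its quantum group over $\mathbb Q(q)$, with generators $x_\beta$. Grade it by $\deg x_\beta=\beta\in\mathbb N^I$. Each degree involves only finitely many generators.

**Theorem B.** *The simple admissible $D(R_v)$-modules are in bijection, $b\mapsto M_b$, with the canonical basis elements of $\mathbf f_\lambda$ of degree $v$. The bijection identifies multiplication with Hall induction.*

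For a sequence $\boldsymbol\beta=(\beta_1,\dots,\beta_n)$ in $\Pi_\lambda$, let $d_\lambda(\boldsymbol\beta)$ be the constant term of
$$\prod_r z_r^{-\lambda\cdot\beta_r}\prod_{r<s}(z_s/z_r)^{-\langle\beta_r,\beta_s\rangle}(1-z_s/z_r)^{(\beta_r,\beta_s)},$$
where the last factors are expanded in powers of $z_s/z_r$. Write $b=\sum c_{\boldsymbol\beta}(q)\,x_{\beta_1}\cdots x_{\beta_n}$, with only quantum factorials in the denominators. Put $d_\lambda(b)=\sum c_{\boldsymbol\beta}(-1)\,d_\lambda(\boldsymbol\beta)$.

**Theorem C.** *For every $\lambda$, the finite-dimensional irreducible representations of the quantum Hamiltonian reduction*
$$\mathcal A^0_\lambda=\Big(D(R_v)\big/D(R_v)\{\xi_R-\textstyle\sum\lambda_i\operatorname{tr}\xi_i\}\Big)^{G_v}$$
*are the nonzero spaces $M_b^{G_v}$, without repetition. Moreover $\dim M_b^{G_v}=d_\lambda(b)$.*

Framings are included by adding a vertex (§7). The reduction equals $\mathcal A_\lambda(v)$ when the moment map is flat or $\lambda$ is Zariski generic [BL]. Theorem C also covers parameters of infinite homological dimension.

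For $\lambda=0$, Theorem B is Lusztig's conjectured microlocal characterization of his perverse sheaves. Hennecart [H] proved this in affine type, and a general proof is announced in [FLX]. I know of no earlier version of Theorems B and C for general $Q$ and $\lambda$.

### Aspherical parameters

Let $\Gamma\subset SL_2(\mathbb C)$ be a nontrivial finite group and $\Gamma_n=S_n\ltimes\Gamma^n$. Let $H_c$ be the symplectic reflection algebra of $\Gamma_n$. We use the coordinates $c=(\lambda,k)$ of [E], in which $(\lambda,\delta)=1$. Let $e$ be the averaging idempotent. The parameter $c$ is *aspherical* if $H_ceH_c\ne H_c$. Equivalently, $eH_ce$ has infinite homological dimension [E, Theorem 5.5].

**Theorem D.** *The aspherical locus is the union $\mathsf E_n$ of the hyperplanes*
$$mk+N=0\qquad(1\le N<m\le n),$$
$$(\lambda,\alpha)+mk+N=0\qquad\Big(|m|\le n-1,\ \ 0\le N\le\sqrt{n+m^2/4}+m/2-1\Big),$$
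*where $m,N\in\mathbb Z$ and $\alpha$ runs over the finite root system attached to $\Gamma$.*

This is [E, Conjecture 5.3]. Etingof proved that these hyperplanes are aspherical. Equality was known for $n=1$ and for cyclic $\Gamma$ [DG]. Losev [Lo4] proved the localization conjectures in finite and affine type A, and exactness of global sections for wreath products of types D and E. The localization conjectures for arbitrary quivers are not proved here.

## 2. Preliminaries

Write $R=R_v$, $G=G_v$ and $\mathbb V=T^*R$. Points of $\mathbb V$ are representations of the double quiver. Let $\Lambda_v$ be the set of nilpotent points in the zero fibre of the moment map $\mu$. It is Lagrangian [Lu1, §12]. All good filtrations are taken $G$-stable, and $SS$ denotes singular support.

The Euler operator commutes with $G$, so it acts locally finitely on an admissible module. The order and Bernstein filtrations therefore give such a module the same singular support. The isotypic components of $\operatorname{gr}M$ are finitely generated over $\mathbb C[\mathbb V]^G$. Hence a finitely generated equivariant module $M$ is admissible if and only if $SS(M)\subset\Lambda_v$. In particular, admissible modules are holonomic.

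A simple admissible module $N$ on $R_\alpha\times R_\beta$ is an external product. Indeed, a nonzero $G_\beta$-multiplicity space of $N$ contains a simple admissible $D(R_\alpha)$-module $N'$, and then $N=N'\otimes\operatorname{Hom}_{D(R_\alpha)}(N',N)$.

**Lemma 1.** *Let $M$ be finitely generated and $\lambda$-equivariant. Let $U\subset\mathbb V$ be open, $G$-stable and conic, for either filtration. Suppose that no nonzero submodule of $M$ has singular support disjoint from $U$. Then for every finite-dimensional $G$-module $T$,*
$$\dim(M\otimes T)^G\le\dim\big(\Gamma(U,\operatorname{gr}M)\otimes T\big)^G .$$

*Proof.* The microlocalization of $M$ is a sheaf with a separated filtration whose associated graded is $\operatorname{gr}M$. The kernel of the map from $M$ to its sections over $U$ is the largest submodule with singular support disjoint from $U$, so it is zero. Thus $M$ has a separated $G$-stable filtration whose associated graded embeds in $\Gamma(U,\operatorname{gr}M)$. ∎

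### Induction and restriction

We work in the derived category of $\lambda$-twisted $D$-modules on the stack $\mathcal M_v=R_v/G_v$. It depends only on $\lambda$ modulo $\mathbb Z^I$. For $v=\alpha+\beta$, consider
$$\mathcal M_\alpha\times\mathcal M_\beta\xleftarrow{\ p\ }\mathcal M_{\alpha,\beta}\xrightarrow{\ \pi\ }\mathcal M_v ,$$
where $\mathcal M_{\alpha,\beta}$ classifies representations with a subrepresentation of dimension $\alpha$. The map $p$ is smooth of relative dimension $d=-\langle\beta,\alpha\rangle$, and $\pi$ is projective. The functor $\operatorname{Ind}=\pi_*p^*[d]$ has right adjoint $\operatorname{Res}=p_*\pi^![-d]$. The product $A*B=\operatorname{Ind}(A\boxtimes B)$ is associative.

We need explicit complexes for these functors. Split the underlying graded space as $V'\oplus V''$ with $\dim V'=\alpha$, and let $\mathbb G_m$ scale $V'$. This gives weight decompositions
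$$R=R_-\oplus R_0\oplus R_+,\qquad\mathbb V=\mathbb V_-\oplus\mathbb V_0\oplus\mathbb V_+ .$$
Let $P$ be the stabilizer of $V'$, with Levi factor $L$ and nilradical $\mathfrak u$ of dimension $u$. Put $\mathbb V_P=\mathbb V_0\oplus\mathbb V_+$. Its inclusion $\iota$ into $\mathbb V$ factors as
$$\mathbb V_P\xrightarrow{\ a\ }Y=G\times_P\mathbb V_P\xrightarrow{\ \sigma\ }\mathbb V .$$

We use the following standard fact. Take a bounded complex of $D$-modules with an exhaustive filtration that is bounded below, and suppose $H^*(\operatorname{gr})$ is coherent. Its spectral sequence stabilizes at a finite page. So $\operatorname{gr}H^j$ is a subquotient of $H^j(\operatorname{gr})$, and the two agree on any open set where $H^{j\pm1}(\operatorname{gr})$ vanish.

**Induction.** Let $N$ be a module on $R_0$. Pull it back to $R_0\oplus R_+$ and push it forward to $R$. The result $\widetilde N$ is, as an $L$-module,
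$$\widetilde N=N\otimes\operatorname{Sym}(R_+^*\oplus R_-)\otimes\det R_- .\tag{2}$$
Then $\operatorname{Ind}N$ is the de Rham cohomology of $G/P$ with coefficients in $G\times_P\widetilde N$, shifted by $[u]$. Its associated graded is $R\sigma_*$ of a complex of coherent sheaves on $Y$ in degrees $[-u,0]$. This gives:

**(I)** Each $E\in SS(\operatorname{Ind}N)$ has a subrepresentation $E'$ with $(E',E/E')\in SS(N)$. For $j>0$, the set $SS(H^j\operatorname{Ind}N)$ avoids every open set over which $\sigma$ is finite.

**Restriction.** The coordinates on $R_-$ and the derivatives along $R_+$ commute with one another and with $D(R_0)$. Their symbols cut out $\mathbb V_P$. By adjunction, $\operatorname{Res}M$ is the cohomological Koszul complex of these operators on $M$, shifted by $[u]$. Its associated graded is $\iota^!\operatorname{gr}M[u]$.

Each $\mathbb G_m$-weight space of a coherent sheaf on $\mathbb V_P$ is coherent over $\mathbb V_0$. The projection of $SS(M)\cap\mathbb V_P$ to $\mathbb V_0$ lies in $SS(M)$, because $SS(M)$ is closed and $\mathbb G_m$-stable. Working one weight at a time gives:

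**(R)** $SS(\operatorname{Res}M)\subset SS(M)\cap\mathbb V_0$.

So both functors preserve complexes with admissible cohomology.

Finally, the decomposition and relative hard Lefschetz theorems hold for semisimple holonomic modules [Mo]. For simple admissible $A$ and $B$, the complex $A*B$ is therefore a direct sum of shifted simple modules, in which $M[j]$ and $M[-j]$ occur equally often.

## 3. Unstable modules are induced

For $\theta\in\mathbb R^I$ and $E\in\mathbb V$, put
$$\phi_\theta(E)=\max\{\theta\cdot\dim E':E'\subset E\text{ a subrepresentation}\}.$$
This function is upper semicontinuous. Call $M$ *unstable* if $\phi_\theta>0$ on $SS(M)$ for some $\theta$ with $\theta\cdot v=0$.

The next proof uses weights along a Kirwan–Ness stratum, in the spirit of McGerty and Nevins [MN].

**Proposition 2.** *An unstable simple admissible module $M$ is, up to shift, a summand of $M'*M''$, where $M'$ and $M''$ are simple admissible modules with nonzero dimension vectors.*

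*Proof.* **Step 1: the stratum.** Perturb $\theta$ so that its coordinates are linearly independent over $\mathbb Q$, while $\phi_\theta>\max(0,\theta\cdot v)$ on $SS(M)$. The minimum of $\phi_\theta$ on $SS(M)$ is $\theta\cdot\alpha$ for a unique $\alpha$, and $\alpha\ne0,v$. Use the notation of §2 for this $\alpha$. Define the open sets
$$\Omega=\{\phi_\theta\le\theta\cdot\alpha\}\subset\mathbb V,\qquad\Omega_0=\Omega\cap\mathbb V_0\subset\mathbb V_0 .$$

Let $E'\subset E$ have dimension $\alpha$. Then $E\in\Omega$ if and only if $\phi_\theta(E')=\theta\cdot\alpha$ and $\phi_\theta(E/E')=0$. Hence $\Omega\cap\mathbb V_P=\Omega_0\times\mathbb V_+$.

For $E\in\Omega$, such an $E'$ is unique. Indeed, the sum and intersection of two of them also maximize $\theta$, so both have dimension $\alpha$. Also $\operatorname{Hom}(E',E/E')=0$, since $\theta$ is both $\ge0$ and $\le0$ on the image of a homomorphism.

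Thus over $\Omega$ the map $\sigma$ is proper, injective and unramified, so it is a closed embedding. Its image contains the nonempty set $SS(M)\cap\Omega$.

**Step 2: restriction.** We claim:
$$SS(H^j\operatorname{Res}M)\text{ avoids }\Omega_0\text{ for }j<0,\text{ and meets it for }j=0.\tag{3}$$
Work over $\Omega$ and put $\mathcal G=\operatorname{gr}M$. Equivariant sheaves on $Y$ are flat over $G/P$. So, up to a character independent of $j$,
$$H^j(\iota^!\mathcal G[u])=a^*\mathcal Ext^j(\mathcal O_Y,\mathcal G).$$
This vanishes for $j<0$.

Let $\mathcal G_k\subset\mathcal G$ be the subsheaf killed by the $k$th power of the ideal of $Y$. This is a finite filtration of $\mathcal G$, and $\mathcal G_1\neq0$. If $\mathcal N$ is the normal bundle of $Y$, then
$$\mathcal G_{k+1}/\mathcal G_k\hookrightarrow\operatorname{Sym}^k\mathcal N\otimes\mathcal G_1,\qquad
\mathcal Ext^j(\mathcal O_Y,\mathcal G_{k+1}/\mathcal G_k)=\textstyle\bigwedge^j\mathcal N\otimes\mathcal G_{k+1}/\mathcal G_k .$$

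View the pullbacks under $a$ as $\mathbb G_m$-graded sheaves on $\Omega_0$. Functions on $\mathbb V_+$ have nonpositive weights, so $a^*\mathcal G_1$ has a largest weight $t$. The bundle $a^*\mathcal N$ is a quotient of $\mathbb V_-\otimes\mathcal O$, and $\mathbb V_-$ has weight $-1$. Hence $a^*\mathcal Ext^j(\mathcal O_Y,\mathcal G)$ has weights at most $t-j$.

In weight $t$, the cohomology over $\Omega_0$ is therefore nonzero and concentrated in degree $0$. It survives the spectral sequence, which proves (3).

**Step 3: adjunction.** Let $A=\tau_{\le0}\operatorname{Res}M$. By (I) and (3), the singular support of $B=\tau_{>0}\operatorname{Ind}A$ avoids $\Omega$.

Suppose that the adjunction map $\operatorname{Ind}A\to M$ is zero on $H^0$. Then it factors through $B$, so $A\to\operatorname{Res}M$ factors through $\operatorname{Res}B$. By (R), $SS(\operatorname{Res}B)$ avoids $\Omega_0$. But $A\to\operatorname{Res}M$ is an isomorphism on $H^0$, which contradicts (3).

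So $M$ is a quotient of $H^0\operatorname{Ind}A$. It therefore occurs in the cohomology of $M'*M''$ for some simple constituent $M'\boxtimes M''$ of $H^*(A)$. The decomposition theorem finishes the proof. ∎

## 4. Instability when $(v,v)\le0$

This is the step that handles wild quivers.

**Proposition 3.** *If $v\ne0$ and $(v,v)\le0$, then every simple admissible module $M$ is unstable.*

*Proof.* Choose $\theta\in\mathbb Z^I$ with $\theta\cdot v=0$, such that $\theta\cdot\alpha\ne0$ for every $0<\alpha<v$ not proportional to $v$. Regard $\theta$ as a character of $G$. Let $U_\pm\subset\mathbb V$ be the semistable loci for $\pm\theta$.

Let $S$ be the scheme defined by the annihilator of $\mathcal G=\operatorname{gr}M$. Suppose $M$ is not unstable. By King's criterion, $S$ meets both $U_+$ and $U_-$. The quotients $X_\pm=(S\cap U_\pm)/\!/G$ are projective, because $S$ is supported in the nullcone.

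We first show that $\dim X_+>0$. Take a point $E\in S$ whose orbit is closed in $U_+$. Then $E=\bigoplus E_r^{\oplus m_r}$, with the $E_r$ stable and pairwise non-isomorphic. Their dimension vectors $\gamma_r$ are proportional to $v$.

Let $H$ be the stabilizer of $E$ and $O$ the tangent space to its orbit. The symplectic space $(O^\perp/O)^H$ is the sum of the spaces $\operatorname{Ext}^1(E_r,E_r)$ over the preprojective algebra. Its dimension is
$$\sum_r\big(2-(\gamma_r,\gamma_r)\big)>0 .$$
By Luna's slice theorem, every $H$-invariant covector vanishing on $O$ is the differential of a $G$-invariant function defined near $E$. So there are invariant functions $f,g$ with $\{f,g\}(E)\ne0$. If $X_+$ were finite, both would be constant on $S_{\rm red}$ near $E$. This contradicts the involutivity of $S_{\rm red}$.

Now choose $T$ such that $T^*$ is a $G$-stable generating subspace of $\mathcal G$. Then $\mathcal O_S$ embeds equivariantly in $\mathcal G\otimes T$. Let $h(k)$ be the dimension of the space of $k\theta$-semi-invariants in $M\otimes T$. Since $\dim X_+>0$, the function
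$$h(k)\ge\dim\mathbb C[S]^{G,k\theta}$$
is unbounded as $k\to+\infty$.

Replace $\theta$ by a multiple, so that $-\theta$ gives an ample line bundle $\mathcal O(1)$ on $X_-$. Let $\mathcal F$ be the coherent sheaf of invariants of $\mathcal G\otimes T$ on $X_-$. Since $M$ is simple, Lemma 1 applies to $U_-$ and gives
$$h(k)\le\dim H^0(X_-,\mathcal F(-k)).$$
For large $k$, the right side is the length of the largest zero-dimensional subsheaf of $\mathcal F$. So $h$ is bounded, a contradiction. ∎

## 5. Reflections and generation

Fourier transform along a set of arrows reverses those arrows and changes $\lambda$ by integers. It preserves $G$-multiplicities, hence admissibility. It also commutes with $*$, by the base-change computation of [Lu2, §10.2]. We may therefore make any chosen vertex $i$ a sink. Then
$$R=\operatorname{Hom}(W,V_i)\times R',\qquad G=GL(V_i)\times G',\qquad(v,\epsilon_i)=2v_i-\dim W,$$
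where $W=\bigoplus_{j\to i}V_j$. Let $R^\circ$ be the open set where $W\to V_i$ is surjective. Taking the kernel identifies $R^\circ/GL(V_i)$ with $\mathrm{Gr}\times R'$, where $\mathrm{Gr}$ is the Grassmannian of subspaces of codimension $v_i$ in $W$.

**Lemma 4.** *Suppose $\lambda_i\in\mathbb Z$, $(v,\epsilon_i)>0$ and $v\notin\mathbb N\epsilon_i$. Then every simple admissible module $M$ is unstable.*

*Proof.* If $M|_{R^\circ}=0$, then every $E\in SS(M)$ has a quotient of dimension $\epsilon_i$. So $M$ is unstable for any $\theta\perp v$ with $\theta_i<0$.

Otherwise, since $\lambda_i\in\mathbb Z$, the module $M|_{R^\circ}$ is pulled back from a module $N$ on $\mathrm{Gr}\times R'$. Consider
$$\widetilde R=\{(K,x,r)\in\mathrm{Gr}\times\operatorname{Hom}(W,V_i)\times R':x|_K=0\}.$$
This is a vector bundle over $\mathrm{Gr}\times R'$. The map $\widetilde R\to R$ is proper, and is an isomorphism over $R^\circ$. Hence $M$ is a constituent of the direct image of the pullback of $N$.

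A covector in the singular support of this direct image annihilates $\operatorname{Hom}(W/K,V_i)$ for some $K$. Its component $V_i\to W$ therefore has image in $K$. Since $\dim K=\dim W-v_i<v_i$, this component has a kernel. So every $E\in SS(M)$ has a subrepresentation of dimension $\epsilon_i$. Take $\theta\perp v$ with $\theta_i>0$. ∎

The next lemma is a stack version of the reflection isomorphisms used in [BL].

**Lemma 5.** *Suppose $\lambda_i\notin\mathbb Z$. The categories of equivariant modules for $(v,\lambda)$ and $(s_iv,s_i\lambda)$ are equivalent, as are the equivariant derived categories. The equivalences preserve admissibility and commute with $*$. The categories are zero if $s_iv\notin\mathbb N^I$.*

*Proof.* Consider the locus where $W\to V_i$ has a given proper image. A $\mathbb G_m$ scaling one line outside that image fixes the locus pointwise, and its twist $\lambda_i$ is not an integer. By Kashiwara's equivalence on the rank strata, no nonzero equivariant module is supported off $R^\circ$. Hence restriction to $R^\circ$ is an equivalence.

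The same argument applies to the reflected quiver and the locus where $V_i'\to W$ is injective. Both open stacks equal $(\mathrm{Gr}\times R')/G'$. The relation $\det V_i\otimes\det V_i'=\det W$ changes $\lambda$ into $s_i\lambda$.

This identification is the Bernstein–Gelfand–Ponomarev reflection, which matches short exact sequences with all terms in the open loci. Since all our complexes are extended by zero from those loci, it commutes with $*$.

It remains to check admissibility. A simple module is admissible if and only if the singular support of the corresponding module on $\mathrm{Gr}\times R'$ maps into the $G'$-nullcone of $\mathfrak{gl}(W)\times T^*R'$. Necessity is clear. Sufficiency follows from Lemma 1 with $U=T^*R^\circ$, because $T^*\mathrm{Gr}\to\mathfrak{gl}(W)$ is proper. This criterion is the same on both sides. ∎

If $\lambda_i\notin\mathbb Z$, then $s_i$ matches the positive integral real roots for $\lambda$ with those for $s_i\lambda$. So $s_i\Pi_\lambda=\Pi_{s_i\lambda}$.

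Let $\beta\in\Pi_\lambda$ with $\beta\ne\epsilon_i$ and $(\beta,\epsilon_i)>0$. Then $\lambda_i\notin\mathbb Z$, since otherwise $\beta=s_i\beta+(\beta,\epsilon_i)\epsilon_i$ would decompose $\beta$. By induction on height, a sequence of reflections as in Lemma 5 takes $\beta$ to an integral simple root. This has two consequences.

* For distinct $\beta,\gamma\in\Pi_\lambda$ we have $(\beta,\gamma)\le0$. Reduce to $\beta=\epsilon_i$ and apply the preceding observation to $\gamma$.
* The whole equivariant category in dimension $m\beta$ is that of $D$-modules on $BGL_m$. It has one simple object $\mathcal E_\beta^{(m)}$, which is admissible.

Put $\mathcal E_\beta=\mathcal E_\beta^{(1)}$, and let $q$ denote the shift. The same reduction gives
$$\operatorname{Ext}^*(\mathcal E_\beta,\mathcal E_\beta)=H^*(B\mathbb G_m),\qquad\mathcal E_\beta^{*m}=[m]_q!\,\mathcal E^{(m)}_\beta.\tag{4}$$
For a sequence $\boldsymbol\beta$ in $\Pi_\lambda$, write $\mathcal E_{\boldsymbol\beta}=\mathcal E_{\beta_1}*\cdots*\mathcal E_{\beta_n}$.

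**Proposition 6.** *Every simple admissible module is, up to shift, a summand of some $\mathcal E_{\boldsymbol\beta}$.*

*Proof.* Induct on the height of $v$, for all orientations and parameters together. Unstable modules are handled by Proposition 2. By Proposition 3 we may therefore assume $(v,v)>0$, so that $(v,\epsilon_i)>0$ for some $i$. If $\lambda_i\notin\mathbb Z$, Lemma 5 lowers the height. If $\lambda_i\in\mathbb Z$, Lemma 4 leaves only the case $v=m\epsilon_i$, which is covered by (4). ∎

## 6. Proof of Theorem B

By Proposition 6, nonzero admissible modules exist only in dimensions lying in $\mathbb N\Pi_\lambda$. Restriction preserves admissibility. Hence every proper restriction of $\mathcal E_\beta$ vanishes.

**Lemma 7.** *For sequences $\boldsymbol\beta=(\beta_1,\dots,\beta_n)$ and $\boldsymbol\gamma$ in $\Pi_\lambda$ with the same sum,*
$$\sum_j q^j\dim\operatorname{Hom}(\mathcal E_{\boldsymbol\beta},\mathcal E_{\boldsymbol\gamma}[j])=\frac1{(1-q^2)^n}\sum_\tau q^{-\ell(\tau)}.$$
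*Here $\tau$ runs over the bijections with $\gamma_{\tau(r)}=\beta_r$, and $\ell(\tau)$ is the sum of $(\beta_r,\beta_s)$ over the inversions $r<s$, $\tau(r)>\tau(s)$.*

*Proof.* By adjunction, we must compute maps from $\boxtimes_r\mathcal E_{\beta_r}$ to the iterated restriction of $\mathcal E_{\boldsymbol\gamma}$. By base change, this restriction is a direct image from the stack of representations with two flags. Stratify that stack by the dimension vectors $\eta_{rs}$ of the pieces of the double associated graded.

Each flag induces flags on the graded pieces of the other. A stratum maps to the fibre product, over $\prod\mathcal M_{\eta_{rs}}$, of the two stacks of induced flags. In quotient presentations, this map is given by a linear surjection and a surjection of groups with unipotent kernel. Pulling back and pushing forward along it is therefore a shift.

So we obtain the usual Mackey filtration. The term for $(\eta_{rs})$ first restricts each $\mathcal E_{\gamma_s}$ to $(\eta_{rs})_r$ and then induces along the rows.

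A term vanishes if some $\gamma_s$ is split. No $\beta_r$ is a sum of several $\gamma_s$. Thus only the bijections $\tau$ contribute.

The term for $\tau$ is $\boxtimes_r\mathcal E_{\beta_r}[\ell(\tau)]$. Indeed, for a pair kept in order, the normalizing shifts cancel against the fibre of $p$. For an inverted pair they add up to $\langle\beta_r,\beta_s\rangle+\langle\beta_s,\beta_r\rangle$.

Any two of the bijections differ by transpositions of equal letters, so all $\ell(\tau)$ have the same parity. By (4), the long exact sequences of Hom groups split, and the formula follows. ∎

Let $K$ be the free $\mathbb Z[q^{\pm1}]$-module on the simple admissible modules, with product $*$. The involution $q\mapsto q^{-1}$ fixing the simple modules is multiplicative, by hard Lefschetz. Define a bilinear form on $K$ by
$$\{M,M'\}=\sum_jq^j\dim\operatorname{Hom}(M,M'[j])\ \in\ \delta_{M,M'}+q\mathbb Z[[q]]$$
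for simple $M,M'$. The multiplicities in $\mathcal E_{\boldsymbol\beta}$ are invariant under the involution, so Lemma 7 computes $\{\mathcal E_{\boldsymbol\beta},\mathcal E_{\boldsymbol\gamma}\}$.

That formula is exactly Lusztig's form on the free algebra on the $x_\beta$, with his parameter equal to $q^{-1}$. By definition, $\mathbf f_\lambda$ is the quotient of the free algebra by the radical of this form [Lu2, §1.2].

For $0\ne y\in K\otimes\mathbb Q(q)$, the lowest coefficient of $\{y,y\}$ is a nonzero sum of squares. Hence the radical maps to zero, and $x_\beta\mapsto\mathcal E_\beta$ defines an isometric algebra map
$$\Phi:\mathbf f_\lambda\to K\otimes\mathbb Q(q).$$
It commutes with the bar involutions. By (4), it sends the integral form generated by divided powers into $K$.

Canonical basis elements are integral and bar-invariant, and they satisfy $\{b,b'\}\in\delta_{b,b'}+q\mathbb Z[[q]]$ [Lu2, Theorem 14.2.3]. The norm condition forces the coefficients of $\Phi(b)$ to lie in $\mathbb Z[q]$, with exactly one nonzero constant term, equal to $\pm1$. Bar-invariance then gives $\Phi(b)=\pm M_b$ for a simple module $M_b$. Almost-orthogonality shows that the $M_b$ are distinct.

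Monomials have nonnegative coefficients both in the canonical basis [Lu2, Theorem 14.4.13] and in the basis of simple modules. So every sign is $+$. Finally, Proposition 6 shows that every simple admissible module is some $M_b$. ∎

## 7. Proof of Theorem A

At $q=1$, the integral form of $\mathbf f_\lambda$ specializes to $U(\mathfrak n_\lambda)$ [Lu2, §33.1]. Here $\mathfrak n_\lambda$ is the positive part of the Kac–Moody algebra of $\Pi_\lambda$.

**Lemma 8.** *Sending the generators to root vectors $e_\beta$ embeds $\mathfrak n_\lambda$ in $\mathfrak g$.*

*Proof.* Complete each $e_\beta$ to an $\mathfrak{sl}_2$-triple with $f_\beta\in\mathfrak g_{-\beta}$. For $\beta\ne\gamma$ in $\Pi_\lambda$ we have $(\beta-\gamma,\beta-\gamma)\ge4$, so $[e_\beta,f_\gamma]=0$. The Serre relations follow from integrability. We obtain a homomorphism from the derived Kac–Moody algebra of $\Pi_\lambda$ to $\mathfrak g$.

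Suppose its kernel contains a nonzero homogeneous $y\in\mathfrak n_\lambda$, and take $y$ of least height. The degree of $y$ is not in $\Pi_\lambda$, since those degrees contain only the generators. So each $[f_\beta,y]$ lies in $\mathfrak n_\lambda$ and in the kernel, and hence is zero. By [K, Lemma 1.5], $y=0$. ∎

We use Crawley-Boevey's trick. Form $\widetilde Q$ by adding a vertex $\infty$ and $w_i$ arrows $i\to\infty$. Put $\tilde v=v+\epsilon_\infty$. Extend $\lambda$ and $\theta$ to $\tilde\lambda$ and $\tilde\theta$, both orthogonal to $\tilde v$. Equivariant modules on the framed representation space are the same as $\tilde\lambda$-equivariant modules for $(\widetilde Q,\tilde v)$.

Perturb $\theta$ within its chamber so that $\tilde\theta\cdot\alpha\ne0$ for $0<\alpha<\tilde v$. Choose the sign convention in which the stable locus is $U=\{\phi_{\tilde\theta}=0\}$.

The category of coherent $\mathcal A^\theta_\lambda(v)$-modules is the quotient of the category of finitely generated equivariant modules by those whose singular support avoids $U$ [BL, §2]. Take a simple object supported on $\rho^{-1}(0)$. Represent it by a module $M$ with no nonzero submodule whose singular support avoids $U$. Since $\rho^{-1}(0)$ is projective, Lemma 1 shows that $M$ is admissible.

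Thus the simple objects supported on $\rho^{-1}(0)$ are the images of those $M_b$ whose singular support meets $U$. Let $s$ be their number, and write $\mathbf f=\mathbf f_{\tilde\lambda}$.

By (I), the subspace
$$J=\sum_{\tilde\theta\cdot\alpha>0}\mathbf f_\alpha\,\mathbf f_{\tilde v-\alpha}$$
lies in the span of the remaining $M_b$. So $s\le\dim\mathbf f_{\tilde v}/J$, and specializing to $q=1$ can only increase this dimension.

Order a homogeneous basis of $\mathfrak n_{\tilde\lambda}$ with the $\tilde\theta$-positive elements first. Every PBW monomial of degree $\tilde v$ with at least two factors then begins with a positive element. Therefore
$$s\le\dim(\mathfrak n_{\tilde\lambda})_{\tilde v}.\tag{5}$$

Consider the sum of the root spaces of $\mathfrak g(\widetilde Q)$ with $\infty$-coordinate $1$. It is the integrable $\mathfrak g$-module generated by the lowest weight vector $e_\infty$, of weight $-\omega$. Twisting by the Chevalley involution, which preserves $\mathfrak a$, identifies it with $L_\omega$. The root $\gamma=\epsilon_\infty+\eta$ corresponds to the weight $\omega-\eta$.

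If $\gamma$ is real, then $(\gamma,\gamma)=2$ gives $|\omega-\eta|^2=|\omega|^2$. So $\omega-\eta$ is an extremal weight [K, Proposition 11.4].

By Lemma 8, $(\mathfrak n_{\tilde\lambda})_{\tilde v}$ embeds in $L_\omega[\nu]$. It is spanned by brackets $[e_{\beta_1},[\dots,[e_{\beta_r},e_\gamma]\dots]]$, where $\gamma$ is such a real root and the $\beta_j$ are integral real roots of $Q$. So it lies in $L^{\mathfrak a}_\omega[\nu]$. Combining this with (1) and (5),
$$\dim L^{\mathfrak a}_\omega[\nu]\le\operatorname{rank}\mathsf{CC}\le s\le\dim L^{\mathfrak a}_\omega[\nu].$$
All three inequalities are equalities, which proves Theorem A. ∎

## 8. Proof of Theorem C

The functor $M\mapsto M^G$ is a Serre quotient functor onto $\mathcal A_\lambda^0$-modules. It matches the simple equivariant modules having nonzero invariants with the simple $\mathcal A_\lambda^0$-modules.

Suppose $M$ is simple and $0<\dim M^G<\infty$. Then $(M\otimes T)^G$ is a quotient of $(D(R)\otimes T)^G\otimes_{D(R)^G}M^G$. This is finite-dimensional, since modules of covariants are finitely generated. So $M$ is admissible, and the classification follows from Theorem B.

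For the dimensions, we first claim that for $\beta\in\Pi_\lambda$,
$$\dim(\mathcal E_\beta\otimes T)^{G_\beta}=\dim T\quad\text{if each scalar }z\text{ acts on }T\text{ by }z^{\lambda\cdot\beta}.\tag{6}$$
The functor $M\mapsto(M\otimes T)^{G_\beta}$ is represented by the equivariant module $P_T$ induced from $T^*$. By §5, $P_T\cong\mathcal E_\beta^{\oplus k}$, where $k$ is the left side of (6).

Since $\beta$ is a real root, there is a stable point $E\in\mu^{-1}(0)$ for generic stability [CBV]. Its stabilizer consists of scalars. The moment map of $G_\beta/\mathbb G_m$ is therefore smooth at $E$, and its zero fibre near $E$ is the Lagrangian orbit of $E$. The Koszul complex shows that $P_T$ has multiplicity $\dim T$ along this orbit. As $\beta$ is indivisible, $T$ can be chosen one-dimensional. So $\mathcal E_\beta$ has multiplicity one along the orbit, and (6) follows.

Put $\chi(A)=\sum(-1)^j\dim H^j(A)^G$. On $K$, this functional is linear for the specialization $q=-1$. Apply the de Rham description of induction to $n$-step flags and $N=\boxtimes_r\mathcal E_{\beta_r}$. Bott's formula gives
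$$\chi(\mathcal E_{\boldsymbol\beta})=(-1)^u\dim\big(\widetilde N\otimes\textstyle\bigwedge_{-1}\mathfrak u\otimes\bigwedge_{-1}\mathfrak u^*\big)^L,$$
where $\bigwedge_{-1}$ is the alternating sum of exterior powers.

By (2) and (6), this is a constant term on the torus of scalars $(z_1,\dots,z_n)$. The module $N$ contributes $\prod z_r^{-\lambda\cdot\beta_r}$. For $r<s$, put $t=z_s/z_r$ and $A_{rs}=\beta_r\cdot\beta_s-\langle\beta_r,\beta_s\rangle$, and define $A_{sr}$ likewise.

* The other factors of (2) contribute $t^{A_{rs}}(1-t)^{-A_{rs}-A_{sr}}$.
* The exterior algebras, together with the sign $(-1)^u$, contribute $\big(t^{-1}(1-t)^2\big)^{\beta_r\cdot\beta_s}$.

Multiplying gives $\chi(\mathcal E_{\boldsymbol\beta})=d_\lambda(\boldsymbol\beta)$. By Theorem B, $\dim M_b^G=d_\lambda(b)$. ∎

## 9. Proof of Theorem D

This section is independent of §§2–8. Let $\mathfrak c$ be the affine space of parameters, $S=\mathbb C[\mathfrak c]$, and $H$ the universal algebra over $S$. We use the following known results.

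1. The set $\mathsf E_n$ is aspherical [E, Theorem 5.4]. For $S_n$, the aspherical parameters are exactly $k=-N/m$ with $1\le N<m\le n$ [BE].
2. If $H_c/H_ceH_c$ is infinite-dimensional, then $c$ is aspherical for a proper parabolic subgroup. This follows from the completion theorem [Lo1, Theorem 1.2.1].
3. The algebras $H_c$ and $H_{c'}$ are derived equivalent when $c-c'$ lies in a certain lattice of full rank [GL], [Lo3, Theorem 1.2].
4. The space $HP_0(\mathbb C[\mathbb C^{2n}]^{\Gamma_n})$ has the same finite dimension $r$ as $HH_0(\mathrm{Weyl}_{2n}^{\Gamma_n})$ [ES]. Also $HH_1(\mathrm{Weyl}_{2n}^{\Gamma_n})=0$ [AFLS].
5. The algebra $H_c$ has $\dim L_{\omega_0}^{\mathfrak a}[\omega_0-n\delta]$ finite-dimensional irreducible representations, where $\alpha+m\delta$ counts as integral when $(\lambda,\alpha)+mk\in\mathbb Z$. This is Etingof's counting conjecture, proved in [BL].
6. Let $n=ab$ and let $\alpha+N\delta$ be a positive real root. Along $(\lambda,\alpha)+(b-a)k+N=0$ there is a nonzero finite-dimensional module, due to Etingof and Montarani. It is killed by $e$ exactly when $N\le b-1$ [E, proof of Theorem 5.4].

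The new point is a Hartogs argument that excludes components of codimension at least two.

**Step 1: $A=HH_0(eHe)$ is a free $S$-module of rank $r$.** Passing to associated graded algebras shows that $A$ is generated by $r$ elements. Let $c_0$ be the parameter at which $eH_{c_0}e=\mathrm{Weyl}_{2n}^{\Gamma_n}$. The fibre of $A$ at $c_0$ has dimension $r$.

The Hochschild complex over $S$ is flat, so $HH_1(eH_{c_0}e)=0$ surjects onto $\operatorname{Tor}_1^S(A,\mathbb C_{c_0})$. Hence $A$ is free of rank $r$ near $c_0$. A surjection $S^r\to A$ then has torsion kernel, so it is an isomorphism.

**Step 2: reduction to finite-dimensional modules.** Induct on $n$, and put $U=\mathfrak c\setminus\mathsf E_n$. A proper parabolic subgroup has the form $\Gamma_{n'}\times\prod S_{n_j}$ with $n'<n$, and $\mathsf E_{n'}\subset\mathsf E_n$. By facts 1 and 2, $H_c/H_ceH_c$ is finite-dimensional for every $c\in U$.

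Let $Z\subset\mathfrak c$ be the zero set of $S\cap HeH$. It contains all aspherical parameters, and $H=HeH$ off $Z$. By generic freeness, each component of $Z$ has a dense open subset of aspherical parameters.

**Step 3: $Z\cap U$ has codimension at least two.** Suppose not, and let $c$ be a very general point of a component of codimension at most one. Then $H_c$ has a finite-dimensional simple module killed by $e$. At most one pair of real roots $\pm(\alpha+m\delta)$ is integral at $c$.

By fact 5, such a pair exists, and the weight $\omega_0-n\delta+t(\alpha+m\delta)$ is extremal for some integer $t$. This forces $t(t+m)=n$. The two extremal weights on this string generate the same irreducible $\mathfrak{sl}_2$-module. So $H_c$ has exactly one finite-dimensional simple module.

Choose the sign of $(\alpha,m)$ so that $(\lambda,\alpha)+mk+N=0$ with $\alpha+N\delta$ positive. Write $n=ab$ with $a,b>0$ and $b-a=m$. The module in fact 6 has only that simple module as a constituent, so it is killed by $e$. Hence
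$$0\le N\le b-1=\sqrt{n+m^2/4}+m/2-1,\qquad|m|\le n-1.$$
Thus $c\in\mathsf E_n$, a contradiction.

**Step 4: no point of $U$ is aspherical.** Put $F=HH_0(H)$ and $U^\circ=U\setminus Z$. By Morita invariance, $A\to F$ is an isomorphism over $U^\circ$. Steps 1 and 3 give maps
$$\Gamma(U,F)\to\Gamma(U^\circ,F)=\Gamma(U^\circ,A)=\Gamma(U,A).$$
The composite is a retraction of $A\to F$ over the affine variety $U$. So $A_c\to F_c=HH_0(H_c)$ is injective for every $c\in U$.

The lattice in fact 3 is Zariski dense, so some translate $c'$ of $c$ lies in $U^\circ$. Hochschild homology is a derived invariant, so $\dim F_c=\dim F_{c'}=r$. Hence $A_c\to F_c$ is bijective.

The trace of a nonzero finite-dimensional module killed by $e$ would be a nonzero functional on $F_c$ vanishing on $A_c$. So no such module exists. By Step 2, $H_c=H_ceH_c$. ∎
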